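\documentclass[letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{appendixlemma}{Lemma A.1}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{convention*}{Convention}

\makeatletter
\let\c@equation\c@theorem
\makeatother
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\dr}{\mathrm{dr}}

\title{Higher bounded cohomology of big mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

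\begin{document}

\begin{abstract}
We study the real bounded cohomology of big mapping class groups above degree two. For the sphere minus a Cantor set, and more generally for every uniformly self-similar surface, we show that it vanishes in degrees one through four and is infinite dimensional in degree five and in every degree at least seven. It follows that no infinite-type surface with at least three maximal ends has a boundedly acyclic mapping class group, and that the first non-zero class of positive degree appears in degree two or in degree five. Our vanishing theorem also holds for the homeomorphism and diffeomorphism groups of the $2$-sphere.
\end{abstract}

\maketitle

\section{Introduction}

Bounded cohomology has been part of the study of big mapping class groups from the start, but most of the work on it concerns degree two. In this paper we turn to the higher degrees. All surfaces are connected and orientable, all homeomorphisms preserve orientation, and all cohomology has trivial real coefficients.

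The subject grew out of two examples of Calegari \cite{Cal}. He showed that the mapping class group of the sphere minus a Cantor set is uniformly perfect, so that it has no unbounded quasimorphisms, and he asked whether the plane minus a Cantor set behaves differently. J.~Bavard proved that it does \cite{Bav}. Each example has since become the model for a class of surfaces. Horbez--Qing--Rafi showed that $H^2_b(\Map(S))$ is infinite dimensional whenever $S$ has a \emph{non-displaceable} subsurface of finite type, that is, one which meets all of its images under homeomorphisms \cite{HQR}. Malestein--Tao extended uniform perfectness to the \emph{uniformly self-similar} surfaces \cite{MT}, a class which also contains the blooming Cantor tree surface. Field--Patel--Rasmussen considered connected sums of uniformly self-similar surfaces with a surface of finite type, and proved that stable commutator length and homogeneous quasimorphisms are continuous on their mapping class groups \cite{FPR}. For a uniformly self-similar surface these invariants are zero, and this leaves open whether the group has any bounded cohomology at all.

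There are reasons to expect that it has none. A group is \emph{boundedly acyclic} if its bounded cohomology vanishes in all positive degrees, and the displacement arguments which prove uniform perfectness can often be strengthened to prove bounded acyclicity. This has been done for the compactly supported homeomorphisms of $\R^n$ \cite{MaMo}, for all homeomorphisms of $\R^n$ \cite{FMN}, and for Thompson's group $V$ and the homeomorphism group of the Cantor set \cite{And}. Our main result shows that Calegari's first example follows this pattern for exactly four degrees.

\newcommand{\tMain}{Let $S$ be a uniformly self-similar surface, such as the sphere minus a Cantor set. Then $H^n_b(\Map(S))=0$ for $1\leq n\leq 4$, while $H^n_b(\Map(S))$ has dimension at least $2^{\aleph_0}$ for $n=5$ and for every $n\geq 7$.}

\begin{theorem}\label{T:Main}
\tMain
\end{theorem}

\noindent Together with \cite{HQR}, this locates the first bounded class for all big mapping class groups except those of surfaces with one or two maximal ends, in the sense of Mann--Rafi \cite{MR}. In particular, the following applies to every surface considered in \cite{FPR}.

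\newcommand{\tDichotomy}{Let $S$ be an infinite-type surface with at least three maximal ends. Then $\Map(S)$ is not boundedly acyclic. The least $n>0$ with $H^n_b(\Map(S))\neq 0$ is $2$ if $S$ has a non-displaceable subsurface of finite type, and is $5$ otherwise.}

\begin{corollary}\label{C:Dichotomy}
\tDichotomy
\end{corollary}

Our methods do not decide degree six. They also do not produce classes on the homeomorphism group of the sphere, whose bounded cohomology in high degrees is left open in \cite{MN,FMN}.

\begin{question}
If $S$ is uniformly self-similar, is $H^6_b(\Map(S))$ zero? Is $\Homeo_+(S^2)$ boundedly acyclic?
\end{question}

The vanishing half of Theorem~\ref{T:Main} does carry over to the sphere. Monod--Nariman proved that the homeomorphism and diffeomorphism groups of $S^2$ have no bounded cohomology in degrees two and three \cite{MN}, and we add degree four. We write $\Diff^0_+$ for $\Homeo_+$.

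\newcommand{\tVanishing}{Let $G$ be the mapping class group of a uniformly self-similar surface, or let $G=\Diff^r_+(S^2)$ with $r\in\{0,1,2,\ldots,\infty\}$. Then $H^n_b(G)=0$ for $1\leq n\leq 4$.}

\begin{theorem}\label{T:Vanishing}
\tVanishing
\end{theorem}

The classes of high degree in Theorem~\ref{T:Main} come from an induction which passes through Calegari's second example. Let $\Map(S,*)$ be the mapping class group of $S$ with one marked point. When $S$ is the sphere minus a Cantor set, this is the mapping class group of the plane minus a Cantor set.

\newcommand{\tPunctured}{Let $S$ be a uniformly self-similar surface. Then $H^n_b(\Map(S,*))$ has dimension at least $2^{\aleph_0}$ for $n=3$ and for every $n\geq 5$.}

\begin{theorem}\label{T:Punctured}
\tPunctured
\end{theorem}

Our starting point is the complex of ``fat points'' of Monod--Nariman \cite{MN}, and the vanishing in degrees at most three is a direct adaptation of their argument. Roughly, a class of degree $n+2$ on $\Map(S)$ arises from classes of degree $n$ on the stabilizers of triples of ends, subject to a four-term relation for each quadruple of ends. A subsurface which separates three ends cannot be displaced by their stabilizer, and this is the situation in which \cite{BBF,HQR} produce quasimorphisms. We show by an argument with random walks that no non-zero class of degree two satisfies the relation.

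In degree three we solve the relation, by summing a cocycle on a free group over the subsurfaces which separate the three ends. Sums of this kind, over cosets of a hyperbolically embedded subgroup, are due to Hull--Osin \cite{HO} and, in higher degrees, to Frigerio--Pozzetti--Sisto \cite{FPS}. That free groups have many classes of degree three is a theorem of Soma \cite{Som}. We need classes with a special kind of primitive, and we build them from a weighted version of the counting functions of Brooks \cite{Bro}. The cycles which detect them are modeled on those of Soma and of Franceschini--Frigerio--Pozzetti--Sisto \cite{FFPS}.

\medskip

\noindent\textbf{Outline of paper.} Section~\ref{S:Background} collects background and sets up the double complex used in both halves of the argument. We prove Theorem~\ref{T:Vanishing} in Section~\ref{S:Vanishing}. In Section~\ref{S:Main} we construct the non-zero classes and prove Theorems~\ref{T:Main} and~\ref{T:Punctured} and Corollary~\ref{C:Dichotomy}. The Appendix supplies the free subgroup used in that construction.

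\section{Preliminaries}\label{S:Background}

\subsection{Bounded cohomology and quasimorphisms}

The bounded cohomology $H^*_b(\Gamma)$ of a discrete group $\Gamma$ is the cohomology of the complex of bounded $\Gamma$-invariant functions $\Gamma^{n+1}\to\R$. If $\Gamma\leq G$, one may use bounded $\Gamma$-invariant functions on $G^{n+1}$ instead. The supremum norm induces a seminorm on $H^n_b(\Gamma)$, which does not increase under pullback. We use the following standard facts; see \cite{Fri}. The space $H^1_b(\Gamma)$ is zero, and the seminorm on $H^2_b(\Gamma)$ is a norm. A surjection with amenable kernel induces an isometric isomorphism. Restriction to a normal subgroup with amenable quotient is injective.

The following criterion builds on work of Monod \cite{Mon}.

\begin{theorem}[Campagnolo--Fournier-Facio--Lodha--Moraschini \cite{CFLM}]\label{T:Commuting}
Suppose that for every finitely generated $\Lambda\leq\Gamma$ there is $t\in\Gamma$ such that $\Lambda$ commutes with $t^n\Lambda t^{-n}$ for all $n\geq1$. Then $\Gamma$ is boundedly acyclic.
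\end{theorem}

We detect classes using finite real chains, which carry the $\ell^1$ norm.

\begin{lemma}\label{L:Seminorm}
The class of a bounded cocycle $\omega$ has positive seminorm if and only if there are chains $z_i$ of uniformly bounded norm with $\|\partial z_i\|\to0$ and $\inf_i|\omega(z_i)|>0$. Consequently, a cross product of classes of positive seminorm has positive seminorm.
\end{lemma}

\begin{proof}
For bounded $\beta$ we have $|\omega(z_i)|\leq\|\omega+\delta\beta\|\|z_i\|+\|\beta\|\|\partial z_i\|$, which gives one direction. If the seminorm exceeds $\epsilon>0$, then $\omega$ lies outside the weak-$*$ compact convex set $\{e+\delta\beta\mid\|e\|\leq\epsilon,\ \|\beta\|\leq i\}$. By the Hahn--Banach theorem there is a chain $z_i$ of norm one with $\omega(z_i)>\epsilon+i\|\partial z_i\|$, which gives the other. For the last statement, take shuffle products of such chains.
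\end{proof}

In degree two we use the bar resolution. Each class in $H^2_b(\Gamma)$ has a unique bounded representative $c\colon\Gamma^2\to\R$ with $c(g^m,g^n)=0$ for all $g\in\Gamma$ and $m,n\in\Z$ \cite{Bou}. We call $c$ a \emph{canonical cocycle}. It depends linearly on the class and is compatible with restriction. It defines a central extension $\widetilde\Gamma=\Gamma\times\R$ with product
\[(g,s)(h,t)=(gh,\,s+t+c(g,h)),\]
and $\phi(g,s)=s$ is a homogeneous quasimorphism on $\widetilde\Gamma$ of defect $\|c\|$. Thus $\phi$ is invariant under conjugation and additive on commuting elements. Write $\tilde g=(g,0)$ for the unique lift of $g$ on which $\phi$ vanishes. If $Y\in\widetilde\Gamma$ has image $y\in\Gamma$, then
\begin{equation}\label{E:Lifts}
\phi(\tilde hY)-\phi(Y)=c(h,y)\qquad\text{and}\qquad Y\tilde hY^{-1}=\widetilde{yhy^{-1}}.
\end{equation}
It follows that $c$ is invariant under conjugation, and that $\tilde g\tilde h=\tilde h\tilde g=\widetilde{gh}$ whenever $g$ and $h$ commute.

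\subsection{Infinite-type surfaces and self-similar end spaces}

A surface is determined by its genus, its number of compact boundary components, and its space of ends $E$, taken together with the subset of ends accumulated by genus \cite{Ric}. Homeomorphisms between sets of ends are always required to respect this subset.

Following Mann--Rafi \cite{MR}, write $x\preccurlyeq y$ if every neighborhood of the end $y$ contains a homeomorphic copy of a neighborhood of $x$. Maximal ends for this preorder exist, and each equivalence class of maximal ends is finite or a Cantor set \cite[Proposition~4.7]{MR}. The space $E$ is \emph{self-similar} if, whenever it is partitioned into finitely many clopen sets, one of them contains a clopen copy of $E$. A surface $S$ is \emph{uniformly self-similar} if its genus is zero or infinite, $E$ is self-similar, and the maximal ends form a Cantor set. Until the proof of Corollary~\ref{C:Dichotomy}, $S$ denotes such a surface.

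\begin{lemma}[{\cite[Lemma~3.1]{FPR}}; see also \cite{MT}]\label{L:Halves}
If a clopen set $E'\subset E$ and its complement both contain maximal ends, then $E'$ is homeomorphic to $E$.
\end{lemma}

\begin{definition}
A \emph{cap} is a closed subsurface of $S$ bounded by a single simple closed curve which has maximal ends on both sides.
\end{definition}

Caps form a neighborhood basis at each maximal end, and every cap is homeomorphic to $S$ minus an open disk. More generally, Lemma~\ref{L:Halves} and the classification of surfaces give the following \emph{change of coordinates principle}. Suppose that each of two subsurfaces contains a maximal end and is obtained by removing the interiors of $k\geq1$ disjoint caps. Then every orientation-preserving identification of their boundaries extends to a homeomorphism between them.

\begin{convention*}
In the next subsection and in Section~\ref{S:Vanishing} we treat the two cases of Theorem~\ref{T:Vanishing} together. If $G=\Map(S)$, a \emph{point} means a maximal end. If $G=\Diff^r_+(S^2)$, a \emph{point} is a point of $S^2$ and a \emph{cap} is a $C^r$-embedded closed disk. In that case, change of coordinates is provided by the Schoenflies and disk theorems. A cap is said to contain a point only if it is a neighborhood of that point.
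\end{convention*}

\subsection{The complex of germs}

For a subsurface $W$, let $G(W)$ be the group of elements of $G$ represented by maps supported in the interior of $W$. For a finite set $T$ of points, let $G_T$ be the group of elements represented by maps which are the identity near $T$. We have $G_T=\bigcap_{x\in T}G_{\{x\}}$. For mapping classes, this holds because an element of the intersection has a representative which preserves small disjoint caps about the points of $T$ and fixes every isotopy class of curves in them. By the Alexander method \cite{HMV}, it can be isotoped to be the identity on these caps.

Fix a point $x_0$. A \emph{germ} is a coset $gG_{\{x_0\}}$, and its \emph{base} is the point $g(x_0)$. Every cap contains the base of a germ, since $G$ acts transitively on caps (up to isotopy, if $G=\Map(S)$). Let $X_p$ be the set of $(p+1)$-tuples of germs with distinct bases. The stabilizer $G_t$ of $t\in X_p$ is $G_T$, where $T$ is the set of bases of $t$.

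\begin{lemma}\label{L:Germs}
Let $T$ be a finite set of points.
\begin{itemize}
\item[(a)] If two caps contain $x\in T$ and no other point of $T$, then an element of $G_T$ carries one to the other.
\item[(b)] The group $G$ acts transitively on each $X_p$.
\item[(c)] If $T$ has one or two elements, then $G_T$ is boundedly acyclic.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), remove very small caps about the points of $T$ and apply change of coordinates to what remains on each side of the two boundary curves. For (b), take tuples represented by $(g_i)$ and $(g_i')$ and a very small cap $V$ about $x_0$. Change of coordinates extends the maps $g_i'g_i^{-1}\colon g_iV\to g_i'V$ to the whole surface.

For (c), a finitely generated subgroup of $G_T$ lies in $G(W)$, where $W$ is the complement of two small disjoint caps $V_1,V_2$ which together contain $T$. Choose smaller caps $U_i\subset V_i$ which still together contain $T$, so that each $V_i\setminus U_i$ contains a point. By Theorem~\ref{T:Commuting}, it suffices to find a map $t$ which is the identity on $U_1\cup U_2$ and for which the sets $t^nW$ are pairwise disjoint.

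On the sphere, we may assume that $W$ is a thin band about the equator and that the $U_i$ are polar disks. Let $t$ be supported in a wider band, preserve the meridians, and push the circles of latitude to the north, far enough to move $W$ off itself.

For $S$, begin with this picture and a small round disk $\Delta$ in the interior of $W$. The disks $t^n\Delta$ accumulate on two arcs fixed by $t$. Delete these arcs, and replace each $t^n\Delta$ and each $U_i$ by a copy of a cap. Then $t$ induces a homeomorphism of the resulting surface. This surface has the same genus as $S$, and its end space is the disjoint union of two copies of $E$ and the two-point compactification of $\Z\times E$. Applying Lemma~\ref{L:Halves} to shrinking neighborhoods of two maximal ends decomposes $E$ in the same way, with maximal ends in every piece. So the new surface is homeomorphic to $S$. By change of coordinates, the homeomorphism can be chosen to match $U_1$, $W$ and $U_2$ with the given subsurfaces.
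\end{proof}

Let $L^{p,q}$ be the space of bounded $G$-invariant functions on $X_p\times G^{q+1}$. This is a double complex, with coboundary $\delta_1$ in the germs and $\delta_2$ in the group variables. By Lemma~\ref{L:Germs}(b), evaluation at any $t\in X_p$ identifies the $\delta_2$-cohomology of the column $L^{p,*}$ with $H^*_b(G_t)$. For a class $\zeta$ of this column, let $\zeta_t\in H^*_b(G_t)$ be its evaluation.

\begin{proposition}\label{P:Double}
The total complex of $L^{*,*}$ computes $H^*_b(G)$, and the following hold.
\begin{itemize}
\item[(a)] We have $H^n_b(G)=0$ for $1\leq n\leq3$. Moreover, $H^4_b(G)$ embeds in the space of classes $\zeta\in H^2(L^{2,*})$ such that, for each $t\in X_3$ with faces $t_0,\ldots,t_3$,
\[\sum_{i=0}^3(-1)^i\,\zeta_{t_i}|_{G_t}=0\quad\text{in }H^2_b(G_t).\]
\item[(b)] Let $q\geq1$, and let $\Theta\in L^{2,q}$ satisfy $\delta_1\Theta=\delta_2\Theta=0$. If $\Theta$ evaluates to a non-zero class in $H^q_b(G_t)$ for some $t\in X_2$, then it represents a non-zero class in $H^{q+2}_b(G)$.
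\end{itemize}
\end{proposition}

\begin{proof}
Choose germs $\xi_1,\xi_2,\ldots$ with distinct bases. Sending $f$ to the function $t\mapsto\lim f(\xi_n,t)$, with the limit taken along a free ultrafilter, is a contracting homotopy of norm one for
\[0\to\R\to\ell^\infty(X_0)\to\ell^\infty(X_1)\to\cdots.\]
Since $L^{p,q}\cong\ell^\infty(G^q,\ell^\infty(X_p))$, the row $L^{*,q}$ is a resolution of the space of bounded $q$-cochains of $G$. So the total complex computes $H^*_b(G)$.

The other spectral sequence has $E_1^{p,q}=H^q_b(G_t)$ with $t\in X_p$. The row $q=0$ consists of copies of $\R$, with differentials alternately zero and the identity, and contributes only to degree zero. The row $q=1$ vanishes. By Lemma~\ref{L:Germs}(c), so do the columns $p=0,1$ for $q>0$. The only term of the second page left in total degrees one through four is $E_2^{2,2}$, which is the space described in (a).

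For (b), suppose that $\Theta$ is the total coboundary of $\sum_pB^p$, where $B^p\in L^{p,q+1-p}$. Then $\delta_2B^0=0$. The column $p=0$ is exact in positive degrees, so after subtracting a total coboundary we may assume that $B^0=0$. In the same way we may then assume that $B^1=0$. Now $\Theta=\delta_2B^2$, contrary to the hypothesis.
\end{proof}

\subsection{Subsurface projections}

A \emph{five-holed sphere} in a surface will be an essential subsurface whose interior is a sphere with five punctures, considered up to isotopy. Its curve graph $\mathcal C(Y)$ is hyperbolic \cite{MM}. A locally finite multicurve $\mu$ \emph{cuts} $Y$ if it cannot be isotoped off $Y$. It then has a non-empty projection $\pi_Y(\mu)\subset\mathcal C(Y)$ of uniformly bounded diameter, and $d_Y(\mu,\nu)$ denotes the diameter of $\pi_Y(\mu)\cup\pi_Y(\nu)$. A pants decomposition cuts every five-holed sphere. We say that $Y$ and $Z$ \emph{overlap} if the boundary of each cuts the other. Two five-holed spheres which do not overlap are equal or disjoint.

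We need the inequality of Behrstock \cite{Beh}: there is a constant $B$ such that, if $Y$ and $Z$ overlap and $\mu$ cuts both, then
\begin{equation}\label{E:Behrstock}
\min\{d_Y(\mu,\partial Z),\,d_Z(\mu,\partial Y)\}\leq B.
\end{equation}
Leininger's proof, recorded in \cite{Man}, gives a constant which is independent of the ambient surface. Only finitely many curves are involved, so the inequality holds in surfaces of infinite type as well.

\section{Proof of Theorem \ref{T:Vanishing}}\label{S:Vanishing}

In this section we show that the four-term relation in Proposition~\ref{P:Double}(a) has no non-zero solution. We begin with a result about abstract groups. It produces a random element next to which any commuting element can be inserted almost without changing the growth rate of $\phi$.

All random elements take finitely many values. Let $c$ be a canonical cocycle on $\Gamma$. The \emph{drift} of a random element $X$ of $\widetilde\Gamma$ is
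\[\dr(X)=\lim_{N\to\infty}\frac1N\,\Ex\,\phi(X_1\cdots X_N),\]
where the $X_l$ are independent copies of $X$. The limit exists because the expectations are additive in $N$ up to an error of $\|c\|$. Conjugation invariance of $\phi$ gives $\dr(XY)=\dr(YX)$ for independent $X$ and $Y$. Together with \eqref{E:Lifts}, it also gives $|\dr(\tilde gX)-\dr(X)|\leq\|c\|$ for every $g\in\Gamma$. Multiplying $X$ by the central element $(1,s)$ adds $s$ to its drift.

\begin{lemma}\label{L:Insertion}
Let $c$ be a canonical cocycle on $\Gamma$, and let $K\leq\Gamma$ be a subgroup into which every finite subset of $\Gamma$ can be conjugated. For each $\eta>0$ there is a random element $j$ of $K$ such that
\[|\dr(\tilde h\tilde\jmath R)-\dr(\tilde\jmath R)|\leq\eta\]
for every $h\in\Gamma$ which centralizes $K$ and every random element $R$ of $\widetilde\Gamma$ which is independent of $j$.
\end{lemma}

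\begin{proof}
For a random pair $(z,j)$ in $\Gamma\times\Gamma$, set
\[v(z,j)=\inf_{b\in\Gamma}\Ex\,c(z,jb).\]
Let $v^*\leq\|c\|$ be the supremum of $v$ over all random pairs. Conjugating a pair by a fixed element does not change $v$. We may therefore choose a pair $(z,j)$ in $K\times K$ with $v(z,j)\geq v^*-\eta$. We show that this $j$ works.

Given $h$ and $R$, let $e=\dr(\tilde h\tilde\jmath R)-\dr(\tilde\jmath R)$. Fix $N$, and take copies $(z_l,j_l)$ of $(z,j)$ and $R_l$ of $R$ for $1\leq l\leq N$, all independent of one another. Put $X_l=\tilde\jmath_lR_l$, and for $0\leq a\leq N$ put
\[P_a=(\tilde hX_1)\cdots(\tilde hX_a),\qquad W_a=P_aX_{a+1}\cdots X_N.\]
We use lower-case letters for images in $\Gamma$. Now choose $a$ uniformly from $\{0,\ldots,N-1\}$, independently of the rest, and define a new random pair
\[z'=p_a\,z_{a+1}h\,p_a^{-1},\qquad j'=w_a.\]
Since $h$ commutes with $z_{a+1}$, we have $\widetilde{z'}=P_a\tilde z_{a+1}\tilde hP_a^{-1}$. So, for any $b\in\Gamma$, equation \eqref{E:Lifts} gives
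\[c(z',j'b)=\Big[\phi(P_a\tilde z_{a+1}\tilde hX_{a+1}\cdots X_N\tilde b)-\phi(W_{a+1}\tilde b)\Big]+\Big[\phi(W_{a+1}\tilde b)-\phi(W_a\tilde b)\Big].\]
Because $h$ commutes with $j_{a+1}$, the first bracket equals $c(z_{a+1},j_{a+1}b')$, where
\[b'=h\,r_{a+1}x_{a+2}\cdots x_N\,b\,p_a.\]
For each value of $a$, the element $b'$ is independent of $(z_{a+1},j_{a+1})$. The expectation of the first bracket is thus at least $v(z,j)$. The second bracket telescopes when we average over $a$. Hence
\[v^*\geq v(z',j')\geq v^*-\eta+\frac1N\Big(\Ex\,\phi(W_N)-\Ex\,\phi(W_0)-2\|c\|\Big).\]
Letting $N\to\infty$ gives $e\leq\eta$. Replacing $h$ by $h^{-1}$ and $R$ by $\tilde hR$ changes the sign of $e$, so $|e|\leq\eta$.
\end{proof}

We return to the group $G$ and describe the configuration to which the lemma will be applied. Let $p,p',q,r$ be distinct points. Let $V_p,V_q,V_r$ be disjoint caps, with $V_p$ containing $p$ and $p'$, $V_q$ containing $q$, and $V_r$ containing $r$. Let $\Pi$ be the complement of their interiors. Choose disjoint caps about $p$ and $p'$ in the interior of $V_p$. Join the first to $V_q$ and the second to $V_r$ by disjoint arcs, each crossing $\partial V_p$ once. These arcs meet $\Pi$ in an arc $\alpha$ from $\partial V_p$ to $\partial V_q$ and an arc $\alpha'$ from $\partial V_p$ to $\partial V_r$. Thickening each arc together with the two caps it joins gives disjoint caps $Z$ and $Z'$, where $Z$ contains $p,q$ and $Z'$ contains $p',r$. Set
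\[A=G(\Pi\setminus Z),\qquad A'=G(\Pi\setminus Z').\]

\begin{lemma}\label{L:Generation}
The subgroup $\langle A,A'\rangle$ is normal in $G(\Pi)$, with cyclic quotient.
\end{lemma}

\begin{proof}
Write $\tau_p,\tau_q,\tau_r$ for Dehn twists about the boundary curves of $\Pi$. We may take $\tau_q\in A'$ and $\tau_r\in A$. On the sphere, $\Pi$ is a pair of pants, and its interior is covered by the complements of $Z$ and $Z'$. By fragmentation \cite{EK,Ban}, $\langle A,A'\rangle$ contains every element which is isotopic to the identity with compact support in the interior of $\Pi$. The quotient of $G(\Pi)$ by these elements is the abelian group generated by the three twists, and the lemma follows.

Now let $G=\Map(S)$. As $\tau_p$ is central in $G(\Pi)$, it is enough to show that $A$, $A'$ and $\tau_p$ generate $G(\Pi)$. Given a homeomorphism $g$ supported in $\Pi$, choose a compact connected subsurface $M\subset\Pi$ containing a neighborhood of $\partial\Pi$, of $\alpha\cup\alpha'$, and of $g(\alpha\cup\alpha')$. Cutting $M$ along either pair of arcs leaves a connected surface. By the classification of compact surfaces, some homeomorphism $f$ of $M$ which fixes $\partial M$ pointwise agrees with $g$ on $\alpha\cup\alpha'$. Then $f^{-1}g\in A$. So we need only consider classes supported in $M$.

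Let $\overline M$ be obtained from $M$ by gluing a disk to $\partial V_q$. The union of this disk and $\alpha$ lies in a collar of $\partial V_p$. Every mapping class of $\overline M$ is therefore induced by a class of $M$ which lies in $A$. By the Birman exact sequence \cite[Section~4.2]{FM}, the kernel of $\Map(M)\to\Map(\overline M)$ is generated by $\tau_q$ and by the maps which push the disk along generators of $\pi_1(\overline M)$. As generators we take loops which miss $\alpha'$, together with one loop which crosses $\alpha'$ once. Pushes along the former lie in $A'$. For the latter, take the simple loop which follows $\alpha$, goes once around $\partial V_p$, and returns. The push along it is a product of powers of $\tau_p$, $\tau_q$, and the twist about the curve surrounding $\partial V_p\cup\alpha\cup\partial V_q$. This last twist lies in $A$.
\end{proof}

\begin{proposition}\label{P:Independence}
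Let $T$ be a set of four points, and let $T_0,\ldots,T_3$ be its three-element subsets. Suppose that the restrictions of classes $\zeta_i\in H^2_b(G_{T_i})$ to $G_T$ have sum zero. Then every $\zeta_i$ is zero.
\end{proposition}

\begin{proof}
Write $T=\{p,p',q,r\}$, with
\[T_0=\{p,p',q\},\quad T_1=\{p,p',r\},\quad T_2=\{p,q,r\},\quad T_3=\{p',q,r\}.\]
Let $c_i$ be the canonical cocycle of $\zeta_i$, so that $\sum_ic_i=0$ on $G_T$. By symmetry it suffices to prove that $c_2=0$. Any two elements of $G_{T_2}$ are supported away from three disjoint caps about $p$, $q$ and $r$. By Lemma~\ref{L:Germs}(a), after conjugating in $G_{T_2}$ we may assume that the cap about $p$ also contains $p'$. Thus it suffices to show that $c_2$ vanishes on $G(\Pi)$ in the configuration above.

Set $C_0=C_1=V_p$, $C_2=Z$ and $C_3=Z'$. The cap $C_i$ contains exactly two points of $T$, and both belong to $T_i$. Let $K_i\leq G_T$ consist of the elements represented by maps which are supported in the interior of $C_i$ and are the identity near $T$. A finite subset of $G_{T_i}$ is supported away from a small cap about the third point of $T_i$. By Lemma~\ref{L:Germs}(a), an element of $G_{T_i}$ carries this cap to the cap complementary to $C_i$, and so conjugates the finite subset into $K_i$.

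Fix $\eta>0$. Let $j_0,\ldots,j_3$ be independent random elements, with $j_i$ given by Lemma~\ref{L:Insertion} for $c_i$ and $K_i\leq G_{T_i}$. All of them lie in $G_T$, as does $G(\Pi)$. So we may form the product $J=\tilde\jmath_0\tilde\jmath_1\tilde\jmath_2\tilde\jmath_3$ in each of the four central extensions. Writing $\dr_i$ for the drift in the $i$th extension, define
\[U_i(g)=\dr_i(\tilde gJ)-\dr_i(J)\qquad\text{for }g\in G(\Pi).\]
Then $|U_i|\leq\|c_i\|$ and $U_i(1)=0$. The value of $\phi$ on a product $\tilde g_1\cdots\tilde g_n$ is $\sum_lc(g_1\cdots g_{l-1},g_l)$, which is linear in the cocycle. Hence $\sum_iU_i=0$.

\medskip

\noindent\textbf{Claim 1:} If $g,h\in G(\Pi)$ and $h$ centralizes $K_i$, then $|U_i(gh)+c_i(g,h)-U_i(g)|\leq\eta$.

\begin{proof}[Proof of Claim 1]
The expression equals $\dr_i(\tilde g\tilde hJ)-\dr_i(\tilde gJ)$. By disjointness of supports, $h$ commutes with $j_0$ and $j_1$, and $j_2$ commutes with $j_3$. The same holds for their lifts. Exchanging $\tilde\jmath_2$ and $\tilde\jmath_3$ if $i=3$, we can thus move $\tilde h$ to the position just before $\tilde\jmath_i$. After a cyclic permutation the two products become $\tilde h\tilde\jmath_iR$ and $\tilde\jmath_iR$, with $R$ independent of $j_i$. Lemma~\ref{L:Insertion} now applies.
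\end{proof}

\noindent\textbf{Claim 2:} There is a bounded function $U$ on $G(\Pi)$ with $U(1)=0$ such that $U(gh)+c_2(g,h)=U(g)$ for all $g\in G(\Pi)$ and $h\in A\cup A'$.

\begin{proof}[Proof of Claim 2]
All of $G(\Pi)$ centralizes $K_0$ and $K_1$. For $i=0,1$, Claim~1 with $g=1$ gives $|U_i|\leq\eta$, and Claim~1 for general $g$ then gives $|c_i|\leq3\eta$ on $G(\Pi)$. As $\eta$ is arbitrary, $c_0=c_1=0$ on $G(\Pi)$. Therefore $c_3=-c_2$ and $|U_2+U_3|\leq2\eta$ there.

The group $A$ centralizes $K_2$ and the group $A'$ centralizes $K_3$. Using Claim~1 with $i=2$ for $h\in A$, and with $i=3$ for $h\in A'$, we obtain
\[|U_2(gh)+c_2(g,h)-U_2(g)|\leq5\eta\qquad\text{for all }h\in A\cup A'.\]
The functions $U_2$ are bounded independently of $\eta$. Take $U$ to be a pointwise limit point of them as $\eta\to0$.
\end{proof}

On the extension of $G(\Pi)$ defined by $c_2$, consider the function $\chi(g,s)=s+U(g)$. By Claim~2, $\chi(X\tilde h)=\chi(X)$ for $h\in A\cup A'$. Also $\chi(X\cdot(1,s))=\chi(X)+s$, and $\chi$ vanishes at the identity. The elements $\tilde h$ and $(1,s)$ generate the preimage of $\langle A,A'\rangle$, so $\chi$ is a homomorphism on this preimage. In other words,
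\[c_2(g,g')=U(g)+U(g')-U(gg')\qquad\text{for }g,g'\in\langle A,A'\rangle.\]
So $\zeta_2$ restricts to zero on $\langle A,A'\rangle$. By Lemma~\ref{L:Generation} it restricts to zero on $G(\Pi)$, and by uniqueness of canonical cocycles $c_2$ vanishes there.
\end{proof}

\noindent{\bf Theorem \ref{T:Vanishing}.} {\em\tVanishing}

\begin{proof}
Proposition~\ref{P:Double}(a) covers $n\leq3$ and embeds $H^4_b(G)$ in a space which is zero by Proposition~\ref{P:Independence}.
\end{proof}

\section{Proof of Theorem \ref{T:Main}}\label{S:Main}

We first construct bounded $3$-cocycles on a free group. The essential property is (a) below. It will ensure that, among any family of overlapping subsurfaces, at most one contributes to the value of the primitive on a given triple.

\begin{lemma}\label{L:Free}
Let $F$ be the free group on $a,b$ with its word metric, and let $D>0$. There is a linear map $\lambda\mapsto\psi^\lambda$ from bounded real sequences to $F$-invariant functions $F^3\to\R$ such that:
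\begin{itemize}
\item[(a)] $\psi^\lambda(x,y,z)=0$ whenever two of $x,y,z$ are within distance $D$;
\item[(b)] $\delta\psi^\lambda$ is bounded; and
\item[(c)] the class of $\delta\psi^\lambda$ has positive seminorm unless $(\lambda_1+\cdots+\lambda_n)/n\to0$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\sigma$ be the automorphism of $F$ given by $a\mapsto aba$ and $b\mapsto ab$. Set $u_n=\sigma^n(a)$, $v_n=\sigma^n(b)$ and $L_n=|u_n|$. Then
\[u_{n+1}=u_nv_nu_n,\qquad v_{n+1}=u_nv_n.\]
So $L_{n+1}\geq2L_n$, the word $u_n$ ends in $a$, and the word $v_n$ ends in $b$. For $k<n$, the word $u_k$ is a suffix of $u_n$ and a prefix of both $u_n$ and $v_n$. The word $u_ku_k=\sigma^k(aa)$ occurs in the infinite Fibonacci word, and so it contains no fourth power \cite{Kar}.

A \emph{$k$-segment} is an oriented segment $I$ of the Cayley tree which reads $u_ku_k$. Identify it with $[-L_k,L_k]$, and let $\pi_I\colon F\to[-L_k,L_k]$ be the nearest point projection. Put $\theta_k(t)=\max\{0,\,1-4|t|/L_k\}$. Let $f_k$ be the alternating function of three variables which satisfies $f_k(-L_k,t,L_k)=\theta_k(t)$ and which vanishes on every triple not containing both $-L_k$ and $L_k$. Define
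\[\psi_I(x,y,z)=f_k(\pi_Ix,\pi_Iy,\pi_Iz),\qquad\psi_k=\sum_{k\text{-segments }I}\psi_I.\]

If $\psi_I(x,y,z)\neq0$, then $I$ lies in the oriented geodesic from one of the three points to another, and the median of $x,y,z$ is at distance less than $L_k/4$ from the midpoint of $I$. In particular, the three points are pairwise more than $3L_k/4$ apart. Two such segments in the same oriented geodesic would give $u_ku_k$ a period less than $L_k/2$, and hence a fourth power. So at most six $k$-segments contribute to any triple.

Choose $k_0$ with $3L_{k_0}/4\geq\max\{D,4\}$, and set $\psi^\lambda=\sum_{k\geq k_0}\lambda_k\psi_k$. This is a finite sum on each triple, it is $F$-invariant, and it satisfies (a).

For (b), fix four points of $F$, and let $\ell$ be the diameter of the set of medians of their four triples. Since $\delta f_k$ is alternating, $\delta\psi_I$ vanishes on the four points unless their projections are distinct. They must then be of the form $-L_k<s<t<L_k$. In this case $s$ and $t$ are the medians, so $\ell=t-s<2L_k$ and
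\[|\delta\psi_I|=|\theta_k(s)-\theta_k(t)|\leq4\ell/L_k.\]
At most $24$ segments contribute for each $k$. Therefore
\[|\delta\psi^\lambda|\leq\|\lambda\|\sum_{k\,:\,2L_k>\ell}\frac{96\,\ell}{L_k}\leq384\,\|\lambda\|.\]

For (c), consider the following $2$-chains, with simplices taken up to translation:
\[T_n=(1,u_n,u_nv_n)-(1,v_n,v_nu_n)+(1,u_nv_n,v_nu_n).\]
The recursion shows that $\kappa=(u_nv_n)^{-1}v_nu_n$ does not depend on $n$. It has length four, and $\partial T_n=(1,\kappa)$.

\medskip

\noindent\textbf{Claim:} For $n\geq1$ and $k\geq k_0$, we have $\psi_k(T_n)=1$ if $k<n$, and $\psi_k(T_n)=0$ otherwise.

\begin{proof}[Proof of Claim]
The third simplex has two vertices at distance four, so it contributes nothing. If $k\geq n$, the words $u_nv_n$ and $v_nu_n$ are too short to contain $u_ku_k$. Let $k<n$. Then $u_ku_k$ occurs in $u_nv_n$ with its midpoint at the junction of the two factors. All the words are positive, so there are no occurrences with the opposite orientation, and the first simplex contributes $1$.

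Suppose that $u_ku_k$ occurs in $v_nu_n$ with its midpoint at distance $d<L_k/4$ from the junction. We cannot have $d=0$, as $u_k$ and $v_n$ end in different letters. But an occurrence of $u_k$ also begins at the junction. So $u_k$ has period $d$ and contains a fourth power, which is impossible. Hence the second simplex contributes nothing.
\end{proof}

Since $H_2(F)=0$, the cycle $T_1-T_0$ bounds a $3$-chain $z$. We have $T_i=\sigma^i_*T_0$, so the chains $z_n=\frac1n\sum_{i=1}^n\sigma^i_*z$ have norm at most $\|z\|$ and boundary $(T_{n+1}-T_1)/n$. By the Claim, $\delta\psi^\lambda(z_n)=\frac1n\sum_{k=k_0}^n\lambda_k$. Now (c) follows from Lemma~\ref{L:Seminorm}.
\end{proof}

We transfer these cocycles to two groups at once. From now on, $G$ is either $\Map(S)$ or $\Map(S,*)$, and in the second case we regard $*$ as a puncture. In the first case, let $Y_0$ be a five-holed sphere whose boundary curves bound disjoint caps $V_1,\ldots,V_5$. In the second case, let $Y_0$ be a five-holed sphere which has $*$ as one hole and whose boundary curves bound disjoint caps $V_2,\ldots,V_5$. Fix a locally finite pants decomposition $P$ containing $\partial Y_0$, and a vertex $o\in\pi_{Y_0}(P)$.

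Let $\Gamma$ be the mapping class group of the interior of $Y_0$, and write $g\mapsto\bar g$ for the natural homomorphism from the stabilizer of $Y_0$ in $G$ to $\Gamma$. By Lemma~A.1 in the Appendix, $\Gamma$ contains a free group $F$ of rank two which fixes each of the five holes and has the following properties.
\begin{itemize}
\item[(F1)] The orbit map $F\to Fo\subset\mathcal C(Y_0)$ is a quasi-isometric embedding.
\item[(F2)] For each $R$, the set of points of $Fo$ within distance $R$ of $\gamma Fo$ has diameter bounded independently of $\gamma\in\Gamma\setminus F$.
\end{itemize}
(Four holes would not suffice, as the hyperelliptic involutions would violate (F2).) Let $H\leq G$ be the preimage of $F$. Choose a map $\rho\colon G\to F$ such that $\rho(1)=1$, such that $\rho(hg)=\bar h\rho(g)$ for $h\in H$, and such that $\rho(g)o$ is a point of $Fo$ nearest to some vertex of $\pi_{Y_0}(gP)$. To do so, define $\rho$ on one element of each coset $Hg$ and extend equivariantly.

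A coset $Y=fH\in G/H$ has an underlying five-holed sphere $|Y|=fY_0$. For an $F$-invariant function $\psi$ on $F^3$, set
\[\psi_Y(g_0,g_1,g_2)=\psi\big(\rho(f^{-1}g_0),\rho(f^{-1}g_1),\rho(f^{-1}g_2)\big).\]
This does not depend on the choice of $f$, and $\psi_{gY}(gg_0,gg_1,gg_2)=\psi_Y(g_0,g_1,g_2)$. Call two cosets \emph{linked} if their underlying subsurfaces are equal or overlap.

\begin{lemma}\label{L:OneTerm}
There is $D>0$ such that the following hold whenever $\psi$ vanishes on all triples having two entries within distance $D$.
\begin{itemize}
\item[(a)] If $Y\neq Y'$ are linked, then $\psi_Y$ and $\psi_{Y'}$ are never non-zero on the same triple.
\item[(b)] If $Y\neq H$ is linked with the coset $H$, then $\psi_Y$ vanishes on $H^3$.
\end{itemize}
\end{lemma}

\begin{proof}
By (F1), the sets $\gamma Fo$ are uniformly quasiconvex, and nearest point projection to them is coarsely Lipschitz. Recall that if two vertices have far apart projections to a quasiconvex set, then a geodesic between them passes close to both projections and stays close to the set in between. In this proof, ``close'' refers to constants independent of $D$, while ``far'' and ``long'' refer to quantities which tend to infinity with $D$.

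Suppose that $\psi_Y(g_0,g_1,g_2)\neq0$, where $Y=fH$, and choose $x_i\in\pi_{Y_0}(f^{-1}g_iP)$. The projections of the $x_i$ to $Fo$ are pairwise far apart. This has two consequences. First, the distances $d_{|Y|}(g_iP,g_jP)$ are large for all $i\neq j$. Second, the center of the triangle $x_0x_1x_2$ is close to $Fo$, and at least two of the three geodesics from the center to the $x_i$ begin with a long segment close to $Fo$.

Now suppose that $\psi_{Y'}(g_0,g_1,g_2)\neq0$ as well. If $|Y'|=|Y|$, then $Y'=fsH$, where $s$ stabilizes $Y_0$ and $\bar s\notin F$. The second consequence then holds for $\bar sFo$ as well as for $Fo$. One of the three geodesics begins with a long segment close to both sets, contradicting (F2). If instead $|Y|$ and $|Y'|$ overlap, then at most one index $i$ has $d_{|Y|}(g_iP,\partial|Y'|)\leq B$. By \eqref{E:Behrstock}, the other two indices satisfy $d_{|Y'|}(g_jP,g_kP)\leq2B$. This contradicts the first consequence for $Y'$, and proves (a).

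For (b), let $g_0,g_1,g_2\in H$. Each $g_iP$ contains $\partial Y_0$. If $|Y|$ overlaps $Y_0$, the distances $d_{|Y|}(g_iP,g_jP)$ are therefore uniformly bounded, and $\psi_Y(g_0,g_1,g_2)=0$. If $|Y|=Y_0$, write $Y=sH$ with $\bar s\notin F$. The set $\pi_{Y_0}(g_iP)$ contains $\bar g_io$, and geodesics between these vertices stay close to $Fo$. By (F2), their projections to $\bar sFo$ are close to one another, and again $\psi_Y(g_0,g_1,g_2)=0$.
\end{proof}

\begin{proposition}\label{P:Step}
Let $i,j\geq0$, and suppose that $H^i_b(\Map(S,*))$ and $H^j_b(\Map(S,*))$ contain classes of positive seminorm. Then:
\begin{itemize}
\item[(a)] $H^{i+j+3}_b(\Map(S,*))$ has a subspace of dimension $2^{\aleph_0}$ whose non-zero elements have positive seminorm; and
\item[(b)] $H^{i+j+5}_b(\Map(S))$ has dimension at least $2^{\aleph_0}$.
\end{itemize}
\end{proposition}

\begin{proof}
Call the given classes $\omega_4$ and $\omega_5$. The group $H$ preserves each of the caps $V_4$ and $V_5$, and the interior of each is homeomorphic to $S\setminus\{*\}$. This gives two homomorphisms $H\to\Map(S,*)$. Pull back $\omega_4$ by the first and $\omega_5$ by the second, and represent the cup product by a bounded $H$-invariant cocycle $\omega$ on $G^{i+j+1}$. For $Y=fH$, let $\omega_Y$ be the translate of $\omega$ by $f$.

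Take $D$ from Lemma~\ref{L:OneTerm} and $\psi=\psi^\lambda$ from Lemma~\ref{L:Free}, and set
\[\Theta_Y=\delta\psi_Y\smile\omega_Y.\]
The functions $\Theta_Y$ are uniformly bounded cocycles of degree $q=i+j+3$, which depend linearly on $\lambda$ and are permuted by $G$. If $\Theta_Y(g_0,\ldots,g_q)\neq0$, then $\psi_Y$ is non-zero on one of the four faces of $(g_0,\ldots,g_3)$. By Lemma~\ref{L:OneTerm}(a), a family of pairwise linked cosets has at most four members with this property.

Since $F$ is free and fixes the holes of $Y_0$, it lifts to $G(Y_0)$. This gives a homomorphism
\[\iota\colon F\times G(V_4)\times G(V_5)\to H.\]
The map $\rho$ agrees with $h\mapsto\bar h$ on $H$. So $\iota^*\Theta_H$ represents the cross product of $[\delta\psi^\lambda]$ with the pullbacks of $\omega_4$ and $\omega_5$ to $G(V_4)$ and $G(V_5)$. These pullbacks have positive seminorm, because $G(V_4)$ and $G(V_5)$ each surject onto $\Map(S,*)$ with kernel generated by the boundary twist. By Lemmas~\ref{L:Seminorm} and~\ref{L:Free}(c), the class of $\iota^*\Theta_H$ has positive seminorm unless the averages of $\lambda$ tend to zero.

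Sequences whose averages tend to zero have codimension $2^{\aleph_0}$ in $\ell^\infty$. Indeed, a bounded sequence which is constant on each interval $[m!,(m+1)!)$ has this property only if it tends to zero, and $\ell^\infty/c_0$ has dimension $2^{\aleph_0}$.

For (a), let $G=\Map(S,*)$. Every $|Y|$ contains the puncture, so any two cosets are linked. Hence $\Theta=\sum_Y\Theta_Y$ is a bounded $G$-invariant cocycle. By Lemma~\ref{L:OneTerm}(b), $\iota^*\Theta=\iota^*\Theta_H$, and (a) follows.

For (b), let $G=\Map(S)$. Let $\varepsilon$ be the orientation cocycle of the cyclically ordered set $\{1,\ldots,5\}$, which is $\pm1$ on triples of distinct elements and $0$ on all other triples. For $Y=fH$ and a germ $\xi$, let $n_Y(\xi)$ be the index $n$ such that $fV_n$ contains the base of $\xi$. This is well defined because $H$ preserves each $V_n$. For $t=(\xi_0,\xi_1,\xi_2)\in X_2$, define
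\[\Theta(t;g_0,\ldots,g_q)=\sum_{Y\in G/H}\varepsilon\big(n_Y(\xi_0),n_Y(\xi_1),n_Y(\xi_2)\big)\,\Theta_Y(g_0,\ldots,g_q).\]

A coset $Y$ has a non-zero coefficient only if the three bases lie in distinct complementary caps of $|Y|$. Any two such cosets $Y,Y'$ are linked. Otherwise $|Y'|$ would lie in a complementary cap $V$ of $|Y|$. The complement of $V$ is connected, misses $|Y'|$, and contains two of the bases, so $|Y'|$ would fail to separate those two bases.

Thus the sum has at most four non-zero terms, and $\Theta$ is bounded. It is $G$-invariant, so $\Theta\in L^{2,q}$. We have $\delta_1\Theta=0$ because $\varepsilon$ is a cocycle, and $\delta_2\Theta=0$ because each $\Theta_Y$ is a cocycle. So $\Theta$ defines a class in $H^{q+2}_b(G)$ which depends linearly on $\lambda$.

Finally, choose $t$ with bases in $V_1$, $V_2$ and $V_3$, in this order. The image of $\iota$ lies in $G_t$, and the coset $H$ has coefficient $1$. By Lemma~\ref{L:OneTerm}(b), the pullback of $\Theta(t;\cdot)$ by $\iota$ is $\iota^*\Theta_H$. Proposition~\ref{P:Double}(b) now shows that the class of $\Theta$ is non-zero unless the averages of $\lambda$ tend to zero.
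\end{proof}

\noindent{\bf Theorem \ref{T:Punctured}.} {\em\tPunctured}

\begin{proof}
Let $\mathcal D$ be the set of degrees in which $\Map(S,*)$ has a class of positive seminorm. Clearly $0\in\mathcal D$. The group $\Map(S,*)$ has non-trivial quasimorphisms, by J.~Bavard for the plane minus a Cantor set \cite{Bav} and by Bavard--Walker in general \cite{BW}. So $2\in\mathcal D$. Proposition~\ref{P:Step}(a) with $(i,j)=(0,0)$, $(2,0)$ and $(2,2)$ gives the theorem in degrees $3$, $5$ and $7$, and shows that these degrees belong to $\mathcal D$. Taking $j=0$, it passes from any $i\in\mathcal D$ to $i+3$. This reaches every $n\geq5$.
\end{proof}

\noindent{\bf Theorem \ref{T:Main}.} {\em\tMain}

\begin{proof}
The vanishing is part of Theorem~\ref{T:Vanishing}. The set $\mathcal D$ above contains $0$, $2$, $3$ and every integer at least $5$. So every non-negative integer other than $1$ is a sum of two elements of $\mathcal D$, and Proposition~\ref{P:Step}(b) gives the rest.
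\end{proof}

\noindent{\bf Corollary \ref{C:Dichotomy}.} {\em\tDichotomy}

\begin{proof}
If $S$ has a non-displaceable subsurface of finite type, then $H^2_b(\Map(S))\neq0$ by \cite{HQR}. Suppose that it has none. By \cite[Section~2]{MR}, each of the following would produce one: finite positive genus; a finite invariant set of at least three ends; or an invariant Cantor set of ends which is disjoint from another non-empty closed invariant set of ends. So $S$ has genus zero or infinity. As there are at least three maximal ends, some equivalence class of them must be a Cantor set, and there can be no other class. By \cite[Proposition~4.8]{MR}, a surface with no non-displaceable subsurface whose maximal ends form a single such class has a self-similar end space. Thus $S$ is uniformly self-similar, and Theorem~\ref{T:Main} applies.
\end{proof}

\section*{Appendix}

Here we obtain the free group used in Section~\ref{S:Main} from known results on acylindrical actions.

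\begin{appendixlemma}
Let $\Gamma$ be the mapping class group of the sphere with five punctures, and let $o$ be a vertex of its curve graph. Then $\Gamma$ contains a free group $F$ of rank two which fixes each puncture and satisfies \textup{(F1)} and \textup{(F2)}.
\end{appendixlemma}

\begin{proof}
The action of $\Gamma$ on the curve graph is non-elementary and acylindrical \cite{Bow}, and $\Gamma$ has no non-trivial finite normal subgroup. By \cite[Theorem~6.14]{DGO}, it therefore contains a hyperbolically embedded free subgroup of each finite rank. Such a subgroup is malnormal \cite[Proposition~4.33]{DGO}. It is also undistorted and Morse \cite{Sis}, hence stable, and stable subgroups of $\Gamma$ have quasi-isometrically embedded orbits in the curve graph \cite{DT}.

Take the rank to be $2\cdot5!+1$. Then three basis elements $x,y,z$ induce the same permutation of the punctures. The elements $xy^{-1}$ and $xz^{-1}$ fix each puncture and generate a free factor $F$ of rank two. Free factors are malnormal and undistorted, so $F$ is malnormal in $\Gamma$ and satisfies (F1).

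For (F2), suppose that two far apart points of $Fo$ lie within $R$ of $\gamma Fo$. By quasiconvexity, there are a constant $R'$ depending only on $R$, a long geodesic $f_0,\ldots,f_m$ in $F$, and elements $f_i'\in F$ with $d(f_io,\gamma f_i'o)\leq R'$. Set $\gamma_i=f_i^{-1}\gamma f_i'$. For any $l$ with $i+l\leq m$, the element $\gamma_i$ moves $o$ by at most $R'$ and carries $(f_i')^{-1}f'_{i+l}\,o$ to within $R'$ of $f_i^{-1}f_{i+l}\,o$.

Fix $l$ large in terms of $R'$. By (F1), the two elements $(f_i')^{-1}f'_{i+l}$ and $f_i^{-1}f_{i+l}$ range over a finite subset of $F$ which does not depend on $\gamma$. For each choice of these two elements, acylindricity leaves boundedly many possibilities for $\gamma_i$. So if $m$ exceeds a constant depending only on $R$, then $\gamma_i=\gamma_j$ for some $i\neq j$. In that case
\[f_jf_i^{-1}=\gamma\,f_j'(f_i')^{-1}\gamma^{-1}\]
is a non-trivial element of $F\cap\gamma F\gamma^{-1}$, and malnormality gives $\gamma\in F$.
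\end{proof}

\end{document}
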